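# A liquid–vapor transition and a triple point for finite-range radial pair potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$ we construct a radial pair potential of finite range for which a one-component gas in $\mathbb R^d$ has a first-order transition with a jump in density. For a second such potential, three phases coexist and the canonical free energy has a kink in the temperature throughout an interval of densities. The proof uses a local, exact version of Bogoliubov linearization.

## 1. Introduction

### 1.1 The problem and previous results

It is a long-standing problem to prove a liquid–vapor transition for identical particles in the continuum with a finite-range or rapidly decaying pair potential [LMP, HJLP]. Simon [S] asked the related question of whether the canonical free energy can fail to be differentiable in the temperature. The main previous results are as follows.

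- Lebowitz and Penrose [LP] obtained the transition in the limit of infinite interaction range.
- Ruelle [R2] treated two symmetric species. Johansson [J] treated slowly decaying potentials in one dimension.
- Lebowitz, Mazel and Presutti [LMP] reached finite range using a four-body repulsion; see also [PT]. The saturated interactions of Dereudre and Renaud-Chan [DR] are also many-body.
- He, Jauslin, Lebowitz and Peled [HJLP] treated a finite-range pair interaction defined through a fixed partition of space into boxes. It is not invariant under general translations or rotations.
- Two preprints of OpenAI [O1, O2] obtain Simon's singularity for radial pair potentials in $\mathbb R^3$. These potentials have infinite range. The better of the two tail bounds is $O(r^{-3-1/32})$, for a bounded continuous potential.

To our knowledge, no transition was known for a radial pair potential of finite range in any Euclidean dimension.

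Call a measurable $v:[0,\infty)\to\mathbb R\cup\{+\infty\}$ *admissible* if it equals $+\infty$ near $0$, is bounded where it is finite, and vanishes for large $r$. Such potentials are stable. Put $H=\sum_{i<j}v(|a_i-a_j|)$ and $Z_{\Lambda,n}=\frac1{n!}\int_{\Lambda^n}e^{-\beta H}$. The pressure and the canonical free energy are the limits along cubes
$$\Pi(\mu,\beta)=\lim\frac1{|\Lambda|}\log\sum_ne^{\mu n}Z_{\Lambda,n},\qquad f(\beta,\rho)=-\lim\frac{\log Z_{\Lambda,\lfloor\rho|\Lambda|\rfloor}}{\beta|\Lambda|}.$$
The pressure is convex in $\theta=(\mu,\beta)$. For positive densities below close packing [R1, Ch. 3],
$$-\beta f(\beta,\rho)=\inf_\mu\{\Pi(\mu,\beta)-\mu\rho\}.\tag{1.1}$$

**Theorem 1.** *Let $d\ge2$.*

*(a) There are an admissible potential and a nonempty open interval of $\beta$ with the following property. For each such $\beta$ there is a $\mu$ at which $\Pi(\cdot,\beta)$ is not differentiable and two translation-invariant Gibbs measures with different densities coexist.*

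*(b) There are an admissible potential and a point $(\mu_c,\beta_c)$ at which three translation-invariant Gibbs measures with distinct densities coexist. Moreover, $\partial_\beta^-f(\beta_c,\rho)>\partial_\beta^+f(\beta_c,\rho)$ for all $\rho$ in a nonempty open interval.*

The potentials are designed for the purpose. They have a hard core, one or two wells bounded by hard barriers, a repulsive part, and a weak attractive tail. We do not treat the Lennard-Jones or square-well potentials.

### 1.2 A general criterion

Call an admissible $v_0$ *molecular* if, for some $r_0>0$, it equals $+\infty$ on $(r_0,2r_0]$ and is nonnegative on $(r_0,\infty)$. Hard spheres are an example. In a configuration of finite energy $H_0$, being within distance $r_0$ is an equivalence relation on the particles (*atoms*). We call its classes *molecules*. A molecule $x$ has a centre of mass $\bar x$ and a bounded number $m(x)$ of atoms.

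On molecules with $m$ atoms, put $dx=e^{-H_0(x)}da_1\cdots da_m/m!$. Set
$$G(x,y)=1-\exp\Big(-\sum_{a\in x,\,b\in y}v_0(|a-b|)\Big)$$
if all these distances exceed $r_0$, and $G(x,y)=1$ otherwise. Then $0\le G\le1$, and $G=0$ when $|\bar x-\bar y|\ge R_0$, for some $R_0$. At $(\mu,\beta)=(h,1)$, the *reference gas* with potential $v_0$ is exactly the gas of molecules with activity $e^{hm(x)}$ and pair factor $1-G$. Let $p(h)$ be its pressure.

Fix a smooth radial $J\ge0$ supported in the ball of radius $1/2$, with $J(0)>0$ and $\int J=1$. Put $K_R=R^{-d}(J*J)(\cdot/R)$. Consider the following hypotheses.

- **(H1)** For some $\mu_0$, the function $t\mapsto p(\mu_0+t)-t^2/2$ attains its maximum $P$ at exactly $q\in\{2,3\}$ points $\rho_1,\dots,\rho_q$. Write $h_\sigma=\mu_0+\rho_\sigma$.
- **(H2)** As an operator on $L^2(dx)$, $G\ge-\delta$, where $\delta\ge0$ and $\delta e^{h_\sigma m(x)}<1$ for all $\sigma$ and $x$.
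- **(H3)** $p''(h_\sigma)<1$ for all $\sigma$.

Section 2 shows that (H2) gives a limiting reference state at $h_\sigma$ and makes $p$ twice continuously differentiable nearby. In particular $p'(h_\sigma)=\rho_\sigma$. Let $e^0_\sigma$ be the energy density of that state, and put
$$\mathbf a_\sigma=(\rho_\sigma,\,-e^0_\sigma+\rho_\sigma^2/2).$$

**Theorem 2.** *Let $d\ge2$, and let $v_0$ be molecular and satisfy (H1)–(H3). Let $v=v_0-K_{1/\gamma}$, where $1/\gamma$ is a sufficiently large integer. If $q=2$, then $v$ has the properties in Theorem 1(a). If $q=3$ and the $\mathbf a_\sigma$ are not collinear, then $v$ has the properties in Theorem 1(b).*

Sections 2–5 prove Theorem 2. Section 6 constructs potentials satisfying its hypotheses.

### 1.3 Method and credit

We start from Bogoliubov linearization as formulated by Bru, de Siqueira Pedra and Lopes [BPL]. One writes a nonlinearity as a difference of convex functions and represents convex terms by Legendre duality. The equilibria are then self-consistent equilibria of linearized problems. Hypothesis (H1) says that the linearized problem has $q$ optimal fields.

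We use this idea in two ways. First, we choose the splitting so that the linearized gases have a spectral gap even though the nonlinear problem has several maximizers. Second, we replace the supremum over one number $t$ by an exact Gaussian integral over a field, the Kac–Siegert or Hubbard–Stratonovich transformation. Each phase is then defined by convex constraints on that field.

The spectral gap argument is due to Boudou, Caputo, Dai Pra and Posta [BCDP] and Kondratiev, Kuna and Ohlerich [KKO]. Göbel et al. [G+] showed that it implies spatial mixing. Combining a conditional gap with convexity of an auxiliary field follows [BB]. Truncated contour weights come from [Z] and, in configuration-dependent form, from [LMP]. Small clusters formed by a well, and the derivation of a kink from three noncollinear slopes, also appear in [O1, O2].

## 2. The reference gas

Consider a probability measure on configurations of molecules with density proportional to
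$$e^{W(\omega)}\prod_{x\in\omega}z(x)\prod_{\{x,y\}\subset\omega}(1-G(x,y))\tag{2.1}$$
relative to $\sum_n dx_1\cdots dx_n/n!$. Here $z\ge0$ is bounded with bounded support, and $W$ is bounded. Suprema over $\omega$ always refer to configurations of finite energy. The hard core bounds the number of molecules.

Write $D_xf(\omega)=f(\omega\cup x)-f(\omega)$ and
$$r(x,\omega)=z(x)e^{D_xW}\prod_{y\in\omega}(1-G(x,y)),\qquad G_\omega(x,y)=1-(1-G(x,y))e^{D_xD_yW}.$$
Thus $r(y,\omega\cup x)=r(y,\omega)(1-G_\omega(x,y))$. Directly from (2.1),
$$E\sum_{x\in\omega}F(x,\omega\setminus x)=E\int r(x,\omega)F(x,\omega)\,dx.\tag{2.2}$$
In particular,
$$\|Df\|^2:=E\int r\,(D_xf)^2dx=E\sum_{x\in\omega}\big(f(\omega)-f(\omega\setminus x)\big)^2.$$
The *support* of $f$ is the region of centres on which it depends.

**Lemma 3.** *(i) Suppose that, for every $\omega$, the operator with kernel $G_\omega$ on $L^2(r(x,\omega)dx)$ is at least $-1+1/C_0$. Then $\operatorname{Var}f\le C_0\|Df\|^2$ for all $f$.*

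*(ii) Suppose that this Poincaré inequality holds, and that $\int|G_\omega(x,y)|\,r(y,\omega)e^{|\bar x-\bar y|/\ell}dy\le C_0$ for all $x,\omega$. Then*
$$|\operatorname{Cov}(f,g)|\le Ce^{-\lambda\operatorname{dist}(\operatorname{supp}f,\operatorname{supp}g)/\ell}\,\|Df\|\,\|Dg\|,\tag{2.3}$$
*where $C,\lambda>0$ depend only on $C_0$.*

*Proof.* Let
$$\mathcal Lf=\sum_{y\in\omega}\big(f(\omega\setminus y)-f(\omega)\big)+\int r(y,\omega)D_yf\,dy.$$
By (2.2), $-\mathcal L$ is bounded and self-adjoint with quadratic form $\|Df\|^2$. Its kernel consists of the constants.

Let $\mathcal L^x$ be the same generator with birth rates $r(y,\omega\cup x)$. It is reversible for the measure (2.1) weighted by $r(x,\cdot)$. Subtracting $\mathcal Lf(\omega)$ from $\mathcal Lf(\omega\cup x)$ gives $-D\mathcal L=\mathcal AD$, where
$$(\mathcal Au)(x,\omega)=(1-\mathcal L^x)u(x,\omega)+\int G_\omega(x,y)r(y,\omega)u(y,\omega)\,dy.$$
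The operator $\mathcal A$ is self-adjoint for the norm $(E\int ru^2dx)^{1/2}$. In (i) we have $\mathcal A\ge1/C_0$. Hence $E(\mathcal Lf)^2\ge\|Df\|^2/C_0$, and the spectral theorem gives the claim.

For (ii), write
$$\operatorname{Cov}(f,g)=\int_0^\infty\langle Df,De^{t\mathcal L}g\rangle\,dt=\int_0^\infty\langle Df,e^{-t\mathcal A}Dg\rangle\,dt.$$
Multiplication by $\vartheta(x)=e^{\operatorname{dist}(\bar x,\operatorname{supp}g)/\ell}$ commutes with $\mathcal L^x$. Schur's test therefore gives $\|\vartheta e^{-t\mathcal A}\vartheta^{-1}\|\le e^{C_0t}$. So the integrand is at most $\|Df\|\|Dg\|\min(e^{C_0t-\operatorname{dist}/\ell},e^{-t/C_0})$ in absolute value. Integrating proves (2.3). ∎

Partition space into unit cubes $i$, called *microcubes*. Let $n_i$ count the atoms of the molecules centred in $i$. For $W=\sum_XW_X$, with $W_X$ supported in the finite set $X$ of microcubes, put
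$$\|W\|=\sup_i\sum_{X\ni i}|X|e^{\operatorname{diam}X}\|W_X\|_\infty.$$
Assume (H2), and fix $\bar h>\max_\sigma h_\sigma$ with $\delta e^{\bar hm(x)}<1$ for all $x$.

**Lemma 4.** *For $z\le e^{\bar hm}$ and small $\|W\|$, the Poincaré inequality and (2.3) hold with $\ell=1$ and uniform constants. For two such systems,*
$$|Ef-E'f|\le C_f\Big(\|W\|+\|W'\|+\sum_je^{-\lambda\operatorname{dist}(j,\operatorname{supp}f)}\Big(\int_{\bar x\in j}|z-z'|\,dx\Big)^{1/2}\Big).\tag{2.4}$$
*Here $C_f$ depends on $f$ only through $\|f\|_\infty$ and the number of microcubes in its support.*

*Proof.* We have $r\le ze^{2\|W\|}$ and $\int|G_\omega-G|e^{|\bar x-\bar y|}dy\le C\|W\|$. So both parts of Lemma 3 apply.

To prove (2.4), switch off $W$ and $W'$ linearly. The derivative of the expectation is $\sum_X\operatorname{Cov}(f,W_X)$, which is $O(\|W\|)$ by (2.3).

Then interpolate by $z_t=(1-t)z+tz'$. The derivative is $\sum_j\operatorname{Cov}(f,g_j)$, where $g_j=\sum_{x\in\omega,\,\bar x\in j}(z'-z)(x)/z_t(x)$. We have
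$$\|Dg_j\|^2\le\frac1{\min(t,1-t)}\int_{\bar x\in j}|z-z'|\,dx.$$
Apply (2.3) and integrate in $t$. ∎

By (2.4), the states with activity $e^{hm}$, $h\le\bar h$, have a translation-invariant infinite-volume limit. Differentiating finite-volume pressures and using (2.3)–(2.4) shows that $p\in C^2(-\infty,\bar h)$, with
$$p'(h)=E_hn_0,\qquad p''(h)=\sum_j\operatorname{Cov}_h(n_0,n_j).\tag{2.5}$$

## 3. Local linearization and pure phases

In Sections 3–5 we multiply all lengths by $\gamma$ and put $N=\gamma^{-d}$. Unit cubes are now called *cells*, and each contains $N$ microcubes. Two cubes are *adjacent* if their closures meet.

We will fix a small $\zeta>0$ and then a large integer $L$. Let $\theta_0=(\mu_0,1)$. The symbol $o(1)$ denotes a quantity tending to zero as $(\gamma,\theta)\to(0,\theta_0)$, with $\zeta,L$ fixed, uniformly in regions and boundary conditions. All statements are for $(\gamma,\theta)$ close enough to $(0,\theta_0)$. The positive constants $C,\lambda$ may change from line to line and do not depend on $L,\gamma,\theta$.

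Write $\omega(u)=\sum_{\text{atoms }a}u(a)$, and let $\omega_c$ be the part of $\omega$ made of molecules centred in the cell $c$. Adding a multiple of $n$ to $H$ does not affect the conclusions, so we take
$$H=H_0-\frac1{2N}\int(J*\omega)^2.$$
Let $\varphi$ be $N^{-1/2}$ times white noise. Then
$$e^{\mu n-\beta H}=E_\varphi\exp\big(\mu n-\beta H_0+\sqrt\beta\,\omega(J*\varphi)\big).\tag{3.1}$$
We work with this joint weight of $\varphi$ and $\omega$.

Put $J_cg=J*(1_cg)$. Give the cell $c$ the *label* $\sigma$ if $\|J_c(\varphi-\rho_\sigma)\|_\infty\le\zeta$, and the label $0$ if there is no such $\sigma$. For small $\zeta$ the label is unique.

On cells labelled $\sigma$, write $\varphi=\rho_\sigma+\psi$. The Cameron–Martin formula makes $\psi$ centred noise and produces a factor $e^{-N\rho_\sigma^2/2}$ per cell. The chemical potential becomes $\mu+\sqrt\beta\rho_\sigma$. The remaining exponent is the sum, over adjacent $c,c'$, of
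$$I_{cc'}(\psi,\omega)=\sqrt\beta\,\omega_{c'}(J_c\psi)-N\rho_\sigma\int_{c'}J_c\psi.$$
The hard core gives $|I_{cc'}|\le CN\|J_c\psi\|_\infty$.

**Definition.** A *$\sigma$-system* is a probability measure proportional to
$$e^{I(\psi,\omega)}\,\nu(d\psi)\,P_{z,W}(d\omega),\qquad I=\sum_{c\in\Lambda}\ \sum_{c'\text{ adjacent to }c}\chi_{cc'}I_{cc'},\qquad 0\le\chi_{cc'}\le1.$$
Here $\Lambda$ is a finite set of cells and $P_{z,W}$ is the measure (2.1). The measure $\nu$ is the law of $N^{-1/2}$ times white noise on $\Lambda$, conditioned on $\|J_c\psi\|_\infty\le\zeta$ for all $c\in\Lambda$. Call $c'$ *active* if some $\chi_{cc'}\ne0$. With a fixed large constant $C_1$, we require:

- $\|W\|\le C_1(|\theta-\theta_0|+\gamma)$, with the norm taken in the original units;
- $z\le e^{(h_\sigma+C_1\zeta)m}$ everywhere;
- $z\ge e^{(h_\sigma-C_1\zeta)m}$ in active cells, except within distance $\gamma R_0$ of their faces.

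Suppose a cube $Q$ of cells and two further layers of cells are labelled $\sigma$. Condition (3.1) on the field outside $Q$, and on the molecules outside $Q$ and the first layer. The result is a $\sigma$-system. The boundary data modify $z$ only near $\partial Q$, and the difference between $\theta$ and $\theta_0$ is absorbed in $W$.

We use the Brascamp–Lieb inequality [BL] in the following form. If the Hessian of $\mathcal U$ in $L^2$ directions is at most $\kappa N$ on the support of $\nu$, with $\kappa<1$, then under the probability measure proportional to $e^{\mathcal U}\nu$,
$$\operatorname{Var}F\le\frac{E\|\nabla F\|_2^2}{(1-\kappa)N}.\tag{3.2}$$
We need this only when $\mathcal U$ and $F$ are linear functionals or smooth functions of $(J_c\psi)_c$. It follows from the finite-dimensional inequality on convex sets by orthogonal projection. Indeed, the projected $J_c\psi$ converge uniformly almost surely, and the law of $\|J_c\psi\|_\infty$ has no atom at $\zeta$.

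**Lemma 5.** *For small $\zeta$ there is $\kappa<1$ such that, in every $\sigma$-system,*
$$\operatorname{Var}\big(I(g,\omega)\mid\psi\big)\le\kappa N\|g\|_2^2\qquad(g\in L^2(\Lambda))$$
*for all $\psi$ satisfying the constraints. The marginal law of $\omega$ satisfies $\operatorname{Var}f\le C\|Df\|^2$.*

*Proof.* Given $\psi$, the activity is at most $e^{(h_\sigma+C\zeta)m}$, so Lemma 4 applies.

Define $u=\sum_c\chi_{cc'}J_cg$ on each cell $c'$. Then $\|u\|_2\le\|J*|g|\|_2\le\|g\|_2$. On $c'$, both $u$ and $\nabla u$ are bounded by $C$ times the $L^2$ norm of $g$ on the adjacent cells. Let $u_i$ be the value of $u$ at the centre of the microcube $i$. By the Poincaré inequality, $I(g,\omega)$ differs from $\sqrt\beta\sum u_in_i$ by a term of variance at most $C\gamma^2N\|g\|_2^2$.

With $C_{ij}=\operatorname{Cov}(n_i,n_j\mid\psi)$,
$$\sum_{i,j}u_iu_jC_{ij}=\sum_iu_i^2\sum_jC_{ij}-\tfrac12\sum_{i,j}(u_i-u_j)^2C_{ij}.$$
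By (2.3), the last sum is $O(\gamma N\|g\|_2^2)$, including the jumps of $u$ across faces. Microcubes within distance $\sqrt\gamma$ of a face contribute $o(N)\|g\|_2^2$ to the first sum. For the other microcubes in active cells, (2.3)–(2.5) give
$$\sum_jC_{ij}\le p''(h_\sigma)+\varepsilon(\zeta)+o(1),\qquad \varepsilon(\zeta)\to0\text{ as }\zeta\to0.$$
Since $\sum u_i^2\le(1+C\gamma)N\|g\|_2^2$, (H3) proves the first claim.

Thus (3.2) applies to the marginal law of $\psi$. The derivative of $E[f\mid\psi]$ in the direction $g$ is $\operatorname{Cov}(f,I(g,\omega)\mid\psi)$. Hence $\|\nabla E[f\mid\psi]\|_2^2\le\kappa N\operatorname{Var}(f\mid\psi)$, and
$$\operatorname{Var}f\le(1-\kappa)^{-1}E\operatorname{Var}(f\mid\psi)\le CE\sum_{x\in\omega}\big(f(\omega)-f(\omega\setminus x)\big)^2.\qquad∎$$

Fix such a $\zeta$.

**Lemma 6.** *In a $\sigma$-system, suppose that $z=e^{h_\sigma m}$ on every active cell within distance $\Delta$ of $c$. Then*
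$$E\|J_c\psi\|_\infty\le Ce^{-\lambda\Delta}+o(1).$$

*Proof.* Define $b=b(\omega)\in L^2(\Lambda)$ by $I(g,\omega)=N\langle b,g\rangle$. Then $|b|\le C$. Adding a molecule changes $b(\xi)$ by $O(1/N)$, and only if its centre is within distance $1$ of $\xi$.

Given $\omega$, the restrictions of $\psi$ to the cells are independent. Each is a linear tilt of a symmetric measure. Switch the tilt on gradually and apply (3.2) with $\kappa=0$. This shows that $\bar\psi=E[\psi\mid\omega]$ satisfies
$$\|\bar\psi\|_{L^2(c')}\le\|b\|_{L^2(c')}.\tag{3.3}$$
Applying (3.2) to $J_{c'}\psi(\xi)$ and its spatial derivatives, and then Sobolev's inequality, gives
$$E\|J_{c'}(\psi-\bar\psi)\|_\infty^2\le C/N.\tag{3.4}$$

Given $\psi$, Lemma 4 gives $\operatorname{Var}(b(\xi)\mid\psi)\le C/N$. Also
$$E[b\mid\psi]=b^0+\int_0^1M_{s\psi}\psi\,ds,\qquad M_\psi(\xi,\xi')=N\operatorname{Cov}(b(\xi),b(\xi')\mid\psi),$$
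where $b^0=E[b\mid\psi=0]$. By (2.4), $b^0=o(1)$ within distance $\Delta-C$ of $c$. Lemma 5 gives $\|M\|\le\kappa$, and (2.3) gives
$$|M(\xi,\xi')|\le Ce^{-|\xi-\xi'|},\qquad|Mg(\xi)|\le C\sum_{c'}e^{-\operatorname{dist}(\xi,c')}\|J_{c'}g\|_\infty.$$

Let $\vartheta=e^{-2\lambda|c'-c|}$ on $c'$. For small $\lambda$, Schur's test gives $\|\vartheta M\vartheta^{-1}\|\le\kappa+C\lambda=:\kappa'<1$. Write $[\![g]\!]=(E\|\vartheta g\|_2^2)^{1/2}$ and split $\psi=\bar\psi+(\psi-\bar\psi)$. The preceding bounds yield
$$[\![b]\!]\le[\![b^0]\!]+\kappa'[\![\bar\psi]\!]+CN^{-1/2}\le Ce^{-\lambda\Delta}+o(1)+\kappa'[\![b]\!].$$
Solve for $[\![b]\!]$ and use (3.3)–(3.4). ∎

**Local means.** Suppose $z=e^{h_\sigma m}$ on all cells within a large distance $\Delta$ of $c$. Let $n(c)$ and $H_0(c)$ be the number of atoms and the reference energy of the molecules centred in $c$, with pair energies split equally. Apply Lemma 4 given $\psi$, and then Lemma 6. Up to errors $Ce^{-\lambda\Delta}+o(1)$, this gives
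$$\frac{En(c)}N=\rho_\sigma,\qquad\frac{EH_0(c)}N=e^0_\sigma,\qquad E\int_c\Big(\frac{J*\omega}N\Big)^2=\rho_\sigma^2.\tag{3.5}$$

**Cutting.** Suppose the partition function $Z'$ is obtained from $Z$ by deleting a set $S$ of terms $I_{cc'}$. Jensen's inequality, applied in both directions, gives
$$|\log Z-\log Z'|\le CN\sum_{(c,c')\in S}(E+E')\|J_c\psi\|_\infty.\tag{3.6}$$
Deleting the reference interaction across an interface, near which the field is bounded, changes $\log Z$ by $O(\gamma N)$ per adjacent cell. To see this, forbid centres within distance $\gamma R_0$ of the interface. This costs $O(\gamma N)$ per cell both before and after the deletion, and the two restricted partition functions agree.

## 4. Contours

### 4.1 Definitions

Group the cells into *blocks* of side $L$. In Sections 4 and 5, $|A|$ is the number of blocks in $A$, and $\partial A$ is the set of blocks outside $A$ and adjacent to it.

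A block is *$\sigma$-correct* if it and all adjacent blocks carry only the label $\sigma\ne0$. A *contour* $\Gamma$ is a finite connected component of the set of incorrect blocks, together with its labels.

In each component of $\Gamma^c$, the blocks adjacent to $\Gamma$ form a connected set [FV, Ch. 7 and App. B]. They are therefore $\sigma$-correct for a single $\sigma$, called the *type* of that component. The type of $\Gamma$ is that of the unbounded component. Denote the bounded components by $O_j$ and their types by $\sigma_j$, and put $V(\Gamma)=\Gamma\cup\bigcup_jO_j$. At most $C_L^n$ contours of $n$ blocks have a given block in $V(\Gamma)$.

Let $A$ be a finite union of blocks with a labelling $s$, and assign a type to each component of $A^c$. Let $\tilde\rho=\rho_\sigma$ on components of type $\sigma$. Let $\tilde\varphi=\varphi$ on $A$ and $\tilde\varphi=\tilde\rho$ on $A^c$. Define
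$$Z(A,s)=E_\varphi\Big[1_s\,Z_0\big(A;\mu+\sqrt\beta J*\tilde\varphi\big)\exp\Big(N\int_{A^c}\tilde\rho\,(J*\tilde\varphi-\tilde\rho)\Big)\Big].\tag{4.1}$$
Here $Z_0(A;h)$ is the reference partition function at inverse temperature $\beta$, for molecules centred in $A$ and chemical potential $h(\cdot)$. When the labels along the boundary agree with the assigned types, (4.1) is exactly the factor belonging to $A$ after all terms $I_{cc'}$ and all reference interactions across the boundary are deleted.

Write $Z(A,\sigma)$ when all labels and types equal $\sigma$. This defines a $\sigma$-system, with expectation $E^\sigma_A$, to which Lemma 6 applies with $\Delta=\infty$. Delete all the $I_{cc'}$ and cut the cells apart. Since $p(h_\sigma)-\rho_\sigma^2/2=P$, we obtain
$$\log Z(A,\sigma)=NL^d|A|\,(P+o(1)).\tag{4.2}$$

### 4.2 The cost of a contour

**Lemma 7.** *There is $\tau>0$, independent of $L$, such that every contour $\Gamma$ with labels $s$ satisfies*
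$$\log Z(\Gamma,s)\le N|\Gamma|\,(PL^d-2\tau+o(1)).$$

*Proof.* On $\Gamma$, write $\varphi=\varphi'+\varphi''$, where $\varphi'$ is the projection onto functions constant on subcubes of side $1/n$. The variables $X_c=\|J_c\varphi''\|_\infty$ are independent of each other and of $\varphi'$. Each has mean $O(N^{-1/2})$ and is $C/(n\sqrt N)$-Lipschitz in the white noise. Gaussian concentration gives, for fixed $C'$,
$$Ee^{C'NX_c}\le e^{N(Cn^{-2}+o(1))}.\tag{4.3}$$

Extend $\varphi'$ by $\tilde\rho$ outside $\Gamma$, and put $u=J*\varphi'$. Replacing $\varphi$ by $\varphi'$ in the last two factors of (4.1) changes their logarithm by at most $CN\sum X_c$. Next,
$$\log Z_0(\Gamma;\mu+\sqrt\beta u)\le N\int_\Gamma p(\mu_0+u)+o(N)\sum_{c\subset\Gamma}(1+\|\varphi'\|_{L^2(c)}).\tag{4.4}$$
To prove this, replace $\theta$ by $\theta_0$, split the cells into cubes of side about $\sqrt\gamma$, drop the repulsion between these cubes, and freeze $u$ on each. The hard core bounds the errors. A cube of side $a$ in the original units has $\log Z_0\le(a+R_0)^dp(h)$, because copies separated by $R_0$ do not interact. Since $p$ is Lipschitz, (4.4) follows.

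Let $U(t)=P+t^2/2-p(\mu_0+t)$. It is continuous and nonnegative, tends to infinity with $|t|$, and vanishes only at the $\rho_\sigma$. Expanding squares gives
$$\int_\Gamma p(\mu_0+u)+\int_{\Gamma^c}\tilde\rho(u-\tilde\rho)-\frac12\int_\Gamma\varphi'^2=PL^d|\Gamma|-\mathcal E,\tag{4.5}$$
where
$$\mathcal E=\int_\Gamma U(u)+\frac12\int_{\Gamma^c}(u-\tilde\rho)^2+\frac12\iint J(\xi-\xi')\big(\varphi'(\xi')-u(\xi)\big)^2d\xi'd\xi\ \ge0.$$
Identity (4.5) also gives $\mathcal E\ge\frac14\int_\Gamma\varphi'^2-CL^d|\Gamma|$.

Call a cell a *defect* if the cells adjacent to it, itself included, do not all have the same nonzero label. The contour contains at least $3^{-d}|\Gamma|$ defects. For each defect $c$, the cube $Q_c$ of $7^d$ cells centred at $c$ lies in $\Gamma$. Let $\mathcal E_c$ be the contribution of $\xi\in Q_c$ to $\mathcal E$.

Since $J$ is bounded below near $0$, chaining overlapping small cubes gives a constant $a$ with $\|\varphi'-a\|^2_{L^2(Q_c)}\le C\mathcal E_c$. Then $|u-a|\le C\sqrt{\mathcal E_c}$ on $c$, and $U(u)\le\mathcal E_c$ somewhere in $c$. Hence there is $\varepsilon_0>0$, independent of $n$ and $L$, with the following property. If $\mathcal E_c<\varepsilon_0$, then for a single $\sigma$,
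$$\|J_{c'}(\varphi'-\rho_\sigma)\|_\infty\le\zeta/2\quad\text{for all }c'\text{ adjacent to }c.$$
So each defect has $\mathcal E_c\ge\varepsilon_0$ or an adjacent cell with $X_{c'}\ge\zeta/2$. Summing over defects gives
$$\tfrac12\mathcal E+\sum_cX_c\ge3\tau|\Gamma|,$$
with $\tau>0$ independent of $n$ and $L$. Consequently
$$Z(\Gamma,s)\le e^{N|\Gamma|(PL^d-3\tau)}\;Ee^{CN\sum X_c}\;E\exp N\Big(\frac12\int_\Gamma\varphi'^2-\frac{\mathcal E}2+o(1)\sum_c(1+\|\varphi'\|_{L^2(c)})\Big).$$

For $0<\varepsilon\le1/2$ we have $\mathcal E/2\ge\varepsilon(\frac14\int_\Gamma\varphi'^2-CL^d|\Gamma|)$. The last expectation is therefore bounded by a product of $n^d$-dimensional Gaussian integrals, one per cell, each at most $e^{N(C\varepsilon+o(1))}$. Use (4.3), and choose $\varepsilon$ and $n$ so that $CL^d(\varepsilon+n^{-2})\le\tau$. ∎

### 4.3 Contour weights

Let $\Lambda$ be a finite union of blocks with connected complement. A labelling of $\Lambda$ is *$\sigma$-diluted* if its two outermost layers of blocks carry only the label $\sigma$. Let $Z^\sigma(\Lambda)$ be the sum of $Z(\Lambda,s)$ over these labellings, with exterior type $\sigma$.

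For a contour $\Gamma$ of type $\sigma$, let $V^+$ consist of the cells within distance $L/3$ of $V(\Gamma)$. Fix the molecules of $\omega$ outside $V^+$. Integrate the weight (3.1) over the molecules in $V^+$, and over the field in $V^+$ and the adjacent cells, requiring the label $\sigma$ outside $V(\Gamma)$. Do this in two ways:

- $Y(\Gamma;\omega)$ has the given labels on $\Gamma$ and $\sigma_j$-diluted labels on each $O_j$;
- $Y'(\Gamma;\omega)$ has the label $\sigma$ on $\Gamma$ and $\sigma$-diluted labels on each $O_j$.

Put $w(\Gamma;\omega)=Y/Y'$. It depends only on molecules outside $V^+$ and within two cells of it.

In $Z^\sigma(\Lambda)$, sum over the external contours, replace each $Y$ by $wY'$, and repeat inside the interiors. This is legitimate because the sets $V^+$ of distinct external contours are at distance at least $L/3-C$, and each weight is independent of the molecules in its own $V^+$. We obtain
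$$Z^\sigma(\Lambda)=Z(\Lambda,\sigma)\,E^\sigma_\Lambda\Big[\sum_{\{\Gamma_i\}}\prod_iw(\Gamma_i;\omega)\Big].\tag{4.6}$$
The sum runs over families of pairwise nonadjacent contours of type $\sigma$ with $\Gamma_i\cup\partial\Gamma_i\subset\Lambda$.

For an arbitrary finite union of blocks $\Lambda$, define $\widehat Z^\sigma(\Lambda)$ by the right side of (4.6), with $w$ replaced by $\min(w,e^{-\tau N|\Gamma|})$.

For fixed $\omega$ and large $N$, the cluster expansion [KP] writes the logarithm of the truncated sum as $\sum_{\bar X\subset\Lambda}\Phi_X(\omega)$. Here $X$ is a connected set of blocks and $\bar X=X\cup\partial X$. The function $\Phi_X$ is supported in $\bar X$, is independent of $\Lambda$, and satisfies
$$\|\Phi_X\|_\infty\le e^{-\tau N|X|/2}.\tag{4.7}$$
In the original units, $\operatorname{diam}\bar X\le CL|X|/\gamma$. Since $d\ge2$, we have $N\gg1/\gamma$, so $\|\sum\Phi_X\|\le\gamma$. The truncated model is therefore itself a $\sigma$-system.

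### 4.4 Surface terms

**Lemma 8.** *There are continuous functions $\pi_\sigma(\theta)$ such that, for every finite union of blocks $\Lambda$,*
$$\big|\log\widehat Z^\sigma(\Lambda)-NL^d|\Lambda|\,\pi_\sigma\big|\le o(N)|\partial\Lambda|.\tag{4.8}$$
*Moreover, for some $\varepsilon_\gamma\to0$ independent of $\theta$,*
$$|\pi_\sigma(\theta)-P-\mathbf a_\sigma\cdot(\theta-\theta_0)|\le o(1)|\theta-\theta_0|+\varepsilon_\gamma.\tag{4.9}$$

*Proof.* For a block $B\not\subset\Lambda$, put $F_B(\Lambda)=\log\widehat Z^\sigma(\Lambda\cup B)-\log\widehat Z^\sigma(\Lambda)$. Drop the terms $\Phi_X$ with $B\subset\bar X$, and cut $B$ off using (3.6) and Lemma 6. By (4.2),
$$F_B(\Lambda)=NL^d(P+o(1)).\tag{4.10}$$
We claim that, for any block $B'$ at block distance at least $3$ from $B$,
$$|F_B(\Lambda\cup B')-F_B(\Lambda)|\le C_LNe^{-\lambda\operatorname{dist}(B,B')}.\tag{4.11}$$

Give each block in a large finite set a parameter $t_B\in[0,1]$, and modify the system as follows:

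- multiply the activity in $B$ by $\min(1,2t_B)^2$;
- for $c\subset B$ and $c'\subset B'$, set $\chi_{cc'}=(2t_B-1)_+(2t_{B'}-1)_+$;
- multiply $\Phi_X$ by $\prod_{B\subset\bar X}t_B$.

These are all $\sigma$-systems, because active cells have full activity. At $t=1_\Lambda$ the partition function is $\widehat Z^\sigma(\Lambda)$, up to a constant factor per block.

Integrating out $\psi$ gives a measure of the form (2.1) with additional terms $\Theta_c=\log\int\exp(\sum_{c'}\chi_{cc'}I_{cc'})\,d\nu$ in $W$. The exponent is a linear functional of $\psi$. Its $t_B$-derivative has $L^2$ norm $O(N)$. Adding a molecule changes the exponent, and its $t_B$-derivative, by functionals that are $O(1)$ both in norm and on the support of $\nu$. By (3.2) with $\kappa=0$,
$$|D_x\Theta_c|\le C,\qquad|D_xD_y\Theta_c|\le C/N,\qquad|D_x\partial_{t_B}\Theta_c|\le C.$$
These quantities vanish unless the molecules lie in cells adjacent to $c$, a set of $dx$-measure $O(N)$. With Lemma 5, this verifies the hypotheses of Lemma 3(ii), with $\ell$ equal to the side of a cell.

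Let $S_B$ be the $t_B$-derivative of the logarithm of the weight of $\omega$. Apart from the terms $\Phi_X$, it is supported within two cells of $B$ and satisfies $\|DS_B\|^2\le C_LN$. The square in the activity multiplier makes this bound uniform as $t_B\to0$.

The mixed derivative of the log partition function in $t_B,t_{B'}$ is $\operatorname{Cov}(S_B,S_{B'})$, plus terms $\Phi_X$ with $B\cup B'\subset\bar X$. By (2.3) and (4.7), it is bounded by the right side of (4.11). Integrating over $(t_B,t_{B'})\in[0,1]^2$ proves the claim.

Order the blocks lexicographically. By (4.11), $F_B(\Lambda)$ has a limit as $\Lambda$ increases to the set of all predecessors of $B$. Call it $NL^d\pi_\sigma$; it does not depend on $B$.

Build any $\Lambda$ by adding its blocks in order. By (4.10)–(4.11), a block at block distance $j$ from $\Lambda^c$ contributes $NL^d\pi_\sigma$ with error at most $N\min(o(1),C_Le^{-\lambda j})$. There are at most $Cj^{d-1}|\partial\Lambda|$ such blocks. Summing over $j$ proves (4.8).

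Along cubes, (4.8) exhibits $\pi_\sigma$ as a uniform limit of continuous functions, so it is continuous. By (4.7), omitting the contours changes it by at most $\gamma$. Without contours, the value at $\theta_0$ tends to $P$ by (4.2), and
$$\nabla_\theta\log Z(\Lambda,\sigma)=E^\sigma_\Lambda\Big(n,\ -H_0+\frac{\omega(J*\tilde\varphi)}{2\sqrt\beta}\Big).$$
By Lemma 6 and (3.5), this is $NL^d|\Lambda|(\mathbf a_\sigma+o(1))$ up to a boundary term. Integrating from $\theta_0$ to $\theta$ proves (4.9). ∎

## 5. Proof of Theorem 2

**Choice of parameters.** Given $L$, choose $\eta>0$ small and then $\gamma$ small.

If $q=2$ and $|\beta-1|$ is less than a small multiple of $\eta$, then (4.9) shows that $\pi_2-\pi_1$ changes sign on $[\mu_0-\eta,\mu_0+\eta]$.

If $q=3$, let $\mathsf A$ be the invertible matrix with rows $\mathbf a_2-\mathbf a_1$ and $\mathbf a_3-\mathbf a_1$. By (4.9), the map
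$$\theta\mapsto\theta-\mathsf A^{-1}(\pi_2-\pi_1,\pi_3-\pi_1)$$
sends the closed $\eta$-ball about $\theta_0$ into itself. It has a fixed point by Brouwer's theorem.

In both cases we obtain $\theta$ at which all the $\pi_\sigma$ are equal. Fix such a $\theta$.

**The truncation has no effect.** We prove by induction on $|V(\Gamma)|$ that, for contours of all types,
$$\sup_\omega w(\Gamma;\omega)\le e^{-\tau N|\Gamma|}.\tag{5.1}$$
By the induction hypothesis, $Z^{\sigma'}(O_j)=\widehat Z^{\sigma'}(O_j)$ for every $\sigma'$ and $j$.

Cut both $Y$ and $Y'$ along the whole boundary of $\Gamma$. If a cell $c$ touches the cut, the cube of radius $L/4$ about $c$, with two further layers, lies in $V^+$ and carries a single nonzero label. After conditioning outside this cube, Lemma 6 applies with $\Delta=L/5$. It applies both before and after the terms $I_{cc'}$ are deleted. By (3.6), cutting changes each of $\log Y$ and $\log Y'$ by at most $N|\Gamma|(CL^de^{-\lambda L}+o(1))$.

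The exterior factors, which contain all dependence on $\omega$, are identical and cancel. Take $L$ so large that $2CL^de^{-\lambda L}\le\tau/2$. Then
$$\log w\le\log\frac{Z(\Gamma,s)}{Z(\Gamma,\sigma)}+\sum_j\log\frac{\widehat Z^{\sigma_j}(O_j)}{\widehat Z^\sigma(O_j)}+N|\Gamma|\Big(\frac\tau2+o(1)\Big).$$
The first term is at most $N|\Gamma|(-2\tau+o(1))$, by Lemma 7 and (4.2). The sum is $o(N)|\Gamma|$, by (4.8) and the equality of the $\pi_\sigma$. This proves (5.1).

**The phases.** Let $\Lambda$ be a large cube, and consider the probability measure with partition function $Z^\sigma(\Lambda)$. Replacing $Y$ by $Y'$ shows that $\Gamma$ is an external contour with probability at most $\sup_\omega w(\Gamma;\omega)$. By (5.1), each block is $\sigma$-correct with probability $1-o(1)$.

Conditioned on that event, (3.5) applies to the cells of the block with $\Delta=L/2$, provided the block is not at the boundary of $\Lambda$. Therefore a subsequential limit $\mathbf b_\sigma$ of $E(n,-H)/(NL^d|\Lambda|)$ satisfies
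$$|\mathbf b_\sigma-\mathbf a_\sigma|\le Ce^{-\lambda L}+o(1).$$
We take $L$ large enough that the $\mathbf b_\sigma$ have distinct first coordinates and, when $q=3$, are not collinear.

Now keep $L$ and $\gamma$ fixed. Labels are unrestricted away from $\partial\Lambda$. Hence the marginal weight of $\omega$ is $e^{\mu n-\beta H}$ times a factor $e^{O(|\partial\Lambda|)}$ depending only on molecules near the boundary. Jensen's inequality gives
$$\Pi(\theta')\ge\Pi(\theta)+\mathbf b_\sigma\cdot(\theta'-\theta)\qquad\text{for all }\theta'.\tag{5.2}$$
Thus $\Pi$ is not differentiable in $\mu$ at $\theta$.

The marginal also satisfies the DLR equations away from the boundary. Average it over translations by points of $\Lambda$ and pass to a local subsequential limit. The hard core gives compactness, and finite range preserves the DLR equations. The limit is a translation-invariant Gibbs measure whose density is the first coordinate of $\mathbf b_\sigma$.

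Finally, let $q=3$ and write $\theta=(\mu_c,\beta_c)$. Inequality (5.2) holds for every point $(\rho,-e)$ of the triangle with vertices $\mathbf b_\sigma$. For an interior point, (1.1) then gives
$$-\beta f(\beta,\rho)\ge\Pi(\theta)-\mu_c\rho-e(\beta-\beta_c),$$
with equality at $\beta_c$. For each $\rho$ strictly between the smallest and largest densities, an interval of values of $e$ is available. So the convex function $\beta\mapsto-\beta f(\beta,\rho)$ has a corner at $\beta_c$. ∎

## 6. Construction of the potentials

We return to the original length units and verify the hypotheses of Theorem 2 for $q=2$ and $q=3$.

Let $k$ be the largest integer for which the $k$-point sets in $\mathbb R^d$ with all distances in $[1,3/2]$ have positive Lebesgue measure. Then $2\le k<\infty$. The relevant masses will be $m_i=k^{i-1}$ for $1\le i\le q$. Write $\mathbf m=(m_i)$.

### 6.1 A mean-field mixture

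Let $g(y)=\min(T,y^{-2})$ for $0\le y\le1/\varepsilon$, and $g(y)=0$ for $y>1/\varepsilon$. Define
$$B(n)=\int_0^\infty(1-e^{-ng(y)})\,dy,\qquad A(n)=B(n)+(1+\varepsilon/2)n,\qquad Q(n)=A(n)-n.$$
Let $A_{ij}=A(m_im_j)$ and $Q_{ij}=Q(m_im_j)$. For $T=\infty$,
$$A(n)=\sqrt{\pi n}+(1-\varepsilon/2)n+\varepsilon^3n^2/6+O(\varepsilon^5).$$
The vectors $(m_i^{1/2})$, $(m_i)$ and $(m_i^2)$ span $\mathbb R^q$. So the matrix $A$ is positive definite for small $\varepsilon$. Also $Q_{ij}>0$, and for $i\ne j$,
$$Q_{ij}^2-Q_{ii}Q_{jj}=\tfrac12\varepsilon\sqrt\pi\,m_im_j(\sqrt{m_i}-\sqrt{m_j})^2+O(\varepsilon^2)>0.$$
The numbers $m_i/\sqrt{Q_{ii}}=\pi^{-1/4}\sqrt{m_i}+O(\varepsilon)$ are distinct. Fix $\varepsilon$, and then a finite $T$, so that all these properties hold.

For weights $w_1=1$ and $w_2,\dots,w_q>0$, define
$$p_0(h)=\max_{\varrho\in\mathbb R_+^q}\Big\{\sum_i\varrho_i(hm_i+\log w_i+1-\log\varrho_i)-\tfrac12\varrho\cdot A\varrho\Big\}.$$
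The problem is strictly concave. Its maximizer is the unique solution of $\varrho_i=w_ie^{hm_i-(A\varrho)_i}$, and
$$p_0'=\mathbf m\cdot\varrho,\qquad p_0''=\mathbf m\cdot(\operatorname{diag}(1/\varrho)+A)^{-1}\mathbf m.\tag{6.1}$$

Put $\mu_i=\mu_0m_i+\log w_i$ for $1\le i\le q$. These are $q$ free parameters. Let
$$\Psi(\varrho)=\sum_i\varrho_i(\mu_i+1-\log\varrho_i)-\tfrac12\varrho\cdot Q\varrho.$$
We have $Q=A-\mathbf m\mathbf m^{\mathsf T}$ and $\frac12(\mathbf m\cdot\varrho)^2=\max_t(t\,\mathbf m\cdot\varrho-t^2/2)$. Bogoliubov linearization thus gives
$$\max\Psi=\max_t\{p_0(\mu_0+t)-t^2/2\}.$$
Maximizers correspond bijectively through $t=\mathbf m\cdot\varrho$. By (6.1), the Hessian of $\Psi$ at a maximizer is negative definite exactly when $p_0''(\mu_0+t)<1$.

**Lemma 9.** *The $\mu_i$ can be chosen so that $\Psi$ has exactly $q$ maximizers $\varrho^1,\dots,\varrho^q$. They are nondegenerate and linearly independent. For $q=3$, the points $(\mathbf m\cdot\varrho^\sigma,\varrho^\sigma_1)$ are not collinear.*

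*Proof.* Put $\varrho_i=sx_i/\sqrt{Q_{ii}}$ and $\mu_i=s\sqrt{Q_{ii}}\,b_i$. As $s\to\infty$, $\Psi/s^2$ is uniformly coercive and converges locally uniformly to
$$b\cdot x-\tfrac12x\cdot\tilde Qx,\qquad\tilde Q_{ij}=Q_{ij}/\sqrt{Q_{ii}Q_{jj}}.$$
The matrix $\tilde Q$ has diagonal entries $1$ and off-diagonal entries greater than $1$. For $b=(1,\dots,1)$, the limit therefore has maximum $1/2$, attained only at the coordinate unit vectors.

Let $U_i$ be a small compact convex neighbourhood in $\mathbb R_+^q$ of the $i$th unit vector. Restrict $b$ to a much smaller cube about $(1,\dots,1)$. On $U_i$, the quantities $b_j-(\tilde Qx)_j$ with $j\ne i$ are negative and bounded away from zero. So the limiting maximum on $U_i$ is $b_i^2/2$. Outside $\bigcup U_i$, the limit stays uniformly below $1/2$.

For large $s$, the Poincaré–Miranda theorem gives $b$ with $\max_{U_i}\Psi/s^2=1/2$ for every $i$. These maxima are global.

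A global maximizer has positive coordinates and solves $\log\varrho_j=\mu_j-(Q\varrho)_j$. If it lies in $U_i$, it therefore has $\varrho_j\le e^{-\lambda s}$ for $j\ne i$. On this convex subset of $U_i$, the matrix $\operatorname{diag}(1/\varrho)+Q$ is positive definite for large $s$. Thus the maximizer in $U_i$ is unique and nondegenerate.

The last two assertions hold when each $x$ is exactly a unit vector, since $m_2/\sqrt{Q_{22}}\ne m_3/\sqrt{Q_{33}}$ for $q=3$. They persist when the $U_i$ are small. ∎

### 6.2 Realization by a radial potential

Let $\{\cdot\}$ denote the fractional part. For $r>3\ell$, set
$$v_0(r)=(1+\varepsilon/2)K_R(r)+g\big(\{r/\iota\}/K_R(r)\big),\tag{6.2}$$
where the second term is zero if $K_R(r)=0$. That term consists of thin repulsive shells with spacing $\iota$. On $[0,3\ell]$, set $v_0=+\infty$ except on the wells described next. Then $v_0$ is molecular with $r_0=3\ell/2$.

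The *weight* of a class of molecules is its $dx$-measure per unit volume.

**Case $q=2$.** Put $v_0=-u$ on $[\ell,3\ell/2]$. Molecules of mass $m$ have weight $c_m\ell^{d(m-1)}e^{um(m-1)/2}$, where $c_1=1$ and $c_m>0$ exactly when $m\le k$. Choose $u$ so that mass $k$ has weight $w_2$. For $1<m<k$, the weight is then $O(\ell^{d(m-1)(1-m/k)})$, which vanishes as $\ell\to0$.

**Case $q=3$.** Put $v_0=-u'$ on $[\ell',3\ell'/2]$ and $v_0=-u$ on $[\ell,3\ell/2]$, with $\ell'\ll\ell$. Choose $u'$ as in the previous case. As $\ell'\to0$, the inner well produces point-like groups of sizes $1$ and $k$, with weights $1$ and $w_2$.

Molecules made of $j\le k$ groups, of which $i$ have size $k$, have limiting weight
$$c_j\binom ji w_2^i\,\ell^{d(j-1)}e^{uS},$$
where $S$ counts pairs of atoms in different groups. Choose $u$ so that this equals $w_3$ for $i=j=k$. Then $e^{uk^3/2}$ is of order $\ell^{-d}$. For every other class with $j\ge2$ we have $S<k^3(j-1)/2$, so its weight vanishes as $\ell\to0$.

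In both cases the masses are uniformly bounded. The weight of mass $m_i$ tends to $w_i$, and all other weights tend to zero. The depths depend continuously on $w$.

In the rest of this section, $o(1)$ refers to choosing $R$ large, then $\iota$ small, then $\ell$ small, and then $\ell'$ small. Estimates are uniform for $h$ and $w$ in compact sets.

**Lemma 10.** *Let $G_0(x,y)=A(m(x)m(y))K_R(\bar x-\bar y)$. Then $\|G-G_0\|=o(1)$ in operator norm on $L^2(dx)$. Also $\int G(x,y)\,d\bar y=A(m(x)m(y))+o(1)$, uniformly in the two shapes. Consequently $G\ge-o(1)$.*

*Proof.* Let $v_s+v_c$ denote the two terms of (6.2), extended to all $r\ge0$. Translations are continuous in $L^1$. So, as $\ell\to0$, we may replace $G$ by
$$1-\exp\big(-n(v_s+v_c)(\bar x-\bar y)\big),\qquad n=m(x)m(y),$$
with an $L^1$ error that vanishes uniformly in the shapes. This function differs from $nv_s+(1-e^{-nv_c})$ by $O(R^{-d})$ in $L^1$.

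As $\iota\to0$, averaging over the period shows that $1-e^{-nv_c}\to B(n)K_R$ weakly-$*$ in $L^\infty[0,R]$. The Fourier transform of a radial function at frequency $\xi$ is its integral against
$$r\mapsto r^{d-1}\int_{S^{d-1}}e^{ir\xi\cdot e}\,de.$$
Because $d\ge2$, these kernels tend to zero in $L^1[0,R]$ as $|\xi|\to\infty$. They therefore form a precompact family, and the Fourier transforms converge uniformly in $\xi$. This proves the first two claims.

The last claim follows because $\widehat K_R\ge0$, the matrix $(A_{ij})$ is positive definite, and the other masses have vanishing weight. ∎

Thus (H2) holds for $h$ in any prescribed compact interval.

**Lemma 11.** *We have $p\to p_0$ in $C^2$ on compact intervals. The densities of molecules of each mass converge to those of the mean-field maximizer. Moreover, with a uniform constant $C$,*
$$p(h)\le C+(h+1)^2/(2+\varepsilon)\qquad\text{for all }h.\tag{6.3}$$

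*Proof.* Work on a large torus of volume $V$, with $z=e^{hm}$ and $W=0$. Section 2 applies there without change, and by (2.4) the torus states converge to the infinite-volume state. By Lemmas 3 and 10, the Poincaré constant is at most $2$.

*Densities.* Put $\varrho(x)=Er(x,\omega)$. Fix $x$, and let $Z_s$ and $E_s$ refer to the activity $z(y)(1-sG(x,y))$. Then $\varrho(x)=z(x)Z_1/Z_0$, and
$$\frac d{ds}\log Z_s=-E_sF,\qquad F(\omega)=\int G(x,y)r(y,\omega)\,dy\le C.$$
With $G_x=G(x,\cdot)$, we have $|D_yF|\le C(GG_x)(y)$ and
$$\|GG_x\|_2\le\|G-G_0\|\,\|G_x\|_2+\|G_0G_x\|_2\le o(1)+CR^{-d/2}.$$
So $\operatorname{Var}F=o(1)$. The measure $E_s$ has density at most $Z_0/Z_s\le e^C$ relative to $E$. Hence $E_sF=EF+o(1)$.

Let $\varrho_m$ be the density of molecules of mass $m$. Translation invariance and Lemma 10 now give
$$\varrho(x)=\exp\Big(hm(x)-\sum_{m'}A(m(x)m')\varrho_{m'}+o(1)\Big).$$
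Every limit point of the densities therefore solves the mean-field equation. This proves convergence of the densities and of $p'$. Convergence of $p$ follows, because both pressures vanish at $-\infty$ and have derivative at most $Ce^h$ for $h\le0$.

*Second derivative.* For a bounded function $\phi$ of the mass, put
$$S_\phi=\sum_{x\in\omega}\phi(m(x)),\qquad T_\phi=\int\phi(m(x))r(x,\omega)\,dx.$$
By (2.2),
$$\operatorname{Cov}(S_\phi,n)=V\sum_m\phi(m)m\varrho_m+\operatorname{Cov}(T_\phi,n).$$
We have $D_yT_\phi=-G(\phi r)(y)$. Replacing $G$ by $G_0$ makes an error of squared $L^2$ norm $o(1)V$. By the Poincaré inequality, $G_0(\phi r)(y)$ has variance at most $C\|G_0(y,\cdot)\|_2^2\le CR^{-d}$. Its mean is $\phi'(m(y))$, where
$$\phi'(m)=\sum_{m'}A(mm')\varrho_{m'}\phi(m').$$
A second use of the Poincaré inequality gives $\operatorname{Var}(T_\phi+S_{\phi'})=o(1)V$. Since $\operatorname{Var}n\le CV$,
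$$V^{-1}\operatorname{Cov}(S_{\phi+\phi'},n)=\sum_m\phi(m)m\varrho_m+o(1).$$
The linear map $\phi\mapsto\phi+\phi'$ converges to an invertible one. Choose $\phi$ with $(\phi+\phi')(m)=m$. Comparing with (6.1) gives $p''=p_0''+o(1)$.

*Global bound.* Drop $v_c\ge0$, and use that $K_R$ is a convolution square. By Cauchy–Schwarz, for large $R$ the intermolecular energy of $n$ atoms in a cube is at least
$$(1+\varepsilon/2)\frac{n^2}{2V'}-n,$$
where $V'$ is the volume of the $R$-neighbourhood of the cube. Maximizing over $n$ and bounding the remaining ideal-gas sum by $e^{CV'}$ proves (6.3). ∎

### 6.3 Proof of Theorem 1

Start from the parameters of Lemma 9. Choose small disjoint closed intervals about the points $t=\mathbf m\cdot\varrho^\sigma$ on which $p_0''(\mu_0+t)<1$. Let $P_\sigma$ be the maximum of $p_0(\mu_0+t)-t^2/2$ on the $\sigma$th interval, regarded as a function of $(\mu_1,\dots,\mu_q)$. Its gradient at the starting point is $\varrho^\sigma$. Hence $(P_1,\dots,P_q)$ is a local diffeomorphism.

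Fix a small closed ball of parameters about the starting point. The corresponding maxima for the true pressure $p$ are continuous in the parameters. By Lemma 11 they converge uniformly to the $P_\sigma$. Brouwer's theorem therefore gives parameters in the ball at which these $q$ maxima are equal.

By $C^2$ convergence, each interval contains exactly one maximizer, it is interior, and $p''<1$ there. By locally uniform convergence and (6.3), all values outside the intervals are strictly smaller. Thus (H1) and (H3) hold, and Lemma 10 gives (H2). For $q=2$, Theorem 2 now proves part (a).

For $q=3$, it remains to check that the $\mathbf a_\sigma$ are not collinear. Apart from classes of vanishing weight, each molecule is a single atom or consists of groups of size $k$. The density of pairs in the inner well is therefore as close as we wish to
$$\tfrac{k-1}2\,(\mathbf m\cdot\varrho^\sigma-\varrho^\sigma_1).$$
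As $\ell'\to0$ we have $u'\to\infty$, while all other contributions to the energy density stay bounded. Divide the second coordinate of $\mathbf a_\sigma$ by $u'$. The resulting points are as close as we wish to
$$\Big(\mathbf m\cdot\varrho^\sigma,\ \tfrac{k-1}2(\mathbf m\cdot\varrho^\sigma-\varrho^\sigma_1)\Big),\qquad\sigma=1,2,3.$$
By Lemma 9 these are not collinear, so neither are the $\mathbf a_\sigma$. Theorem 2 proves part (b). ∎
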